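\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\hopf}{\mathfrak{h}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

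\title[The min-max widths for maps from $\Sp^3$ to $\Sp^2$]{The min-max widths of the Dirichlet energy\\ for maps from $\Sp^3$ to $\Sp^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle Rivi\`ere's conjecture that the Hopf map realizes the four-parameter min-max width of the Dirichlet energy for maps $\Sp^3\to\Sp^2$. The conjecture holds for families of smooth maps, and in the strong $W^{1,2}$-closure of smooth maps. The width there is $8\pi^2$, and every optimal family contains the Hopf map, up to an isometry of $\Sp^3$ and a M\"obius transformation of $\Sp^2$. The proof relaxes the Dirichlet energy to a self-dual abelian Higgs energy with two Higgs fields.

In the whole space $W^{1,2}(\Sp^3,\Sp^2)$ the conjecture fails. We prove that the three-parameter and four-parameter widths of this space both equal $4\pi^2$, and that every optimal family contains the singular suspension of the identity of $\Sp^2$, up to an isometry.
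\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\hopf:\Sp^3\to\Sp^2$, $\hopf(z,w)=(2z\bar w,|z|^2-|w|^2)$, be the Hopf map between the unit spheres. For $u\in\cY\coloneqq W^{1,2}(\Sp^3,\Sp^2)$ we write
\[
E(u)\coloneqq\frac12\int_{\Sp^3}|\rd u|^2,\qquad \bar u\coloneqq\fint_{\Sp^3}u\in\R^3 .
\]
In particular, $E(\hopf)=8\pi^2$. Denote by $\cX$ the strong closure of $C^\infty(\Sp^3,\Sp^2)$ in $\cY$. It is a proper subset, see Bethuel \cite{Bet90}. The Poincar\'e inequality gives $2\pi^2(1-|\bar u|^2)\le\frac23E(u)$, so $\bar u\neq0$ whenever $E(u)<3\pi^2$.

Let $\cZ$ be $\cX$ or $\cY$, and let $\B^k$ be the closed unit ball of $\R^k$. A \emph{$k$-sweepout} in $\cZ$ is a continuous map $\B^k\to\cZ$, $a\mapsto u_a$, such that $E(u_a)<3\pi^2$ on $\partial\B^k$ and
\[
\partial\B^k\to\Sp^2,\qquad a\mapsto \bar u_a/|\bar u_a|
\]
is homotopically nontrivial. The associated \emph{width} is
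\[
W_k(\cZ)\coloneqq\inf_{(u_a)}\max_{a\in\B^k}E(u_a),
\]
and a sweepout is \emph{optimal} if it attains the infimum.

Rivi\`ere \cite{Riv23,Riv20} introduced this min-max problem as a counterpart of the one solved by Marques--Neves \cite{MN14} in their proof of the Willmore conjecture. He conjectured that the four-parameter width is realized by harmonic morphisms and equals $E(\hopf)$. In \cite{Riv23} the boundary energy is required to lie below a small constant. This makes no difference here, since our optimal sweepouts can be taken with arbitrarily small boundary energy. The choice between $\cX$ and $\cY$, on the other hand, decides the answer.

Our first result proves the conjecture in $\cX$. This class contains the canonical families $u\circ\Phi$, with $u$ smooth and $\Phi$ conformal, for which the problem was designed.

\begin{theorem}\label{thm:X}
We have $W_4(\cX)=8\pi^2$. Every optimal $4$-sweepout in $\cX$ contains a map $R\circ\hopf\circ Q$, where $R$ is a M\"obius transformation of $\Sp^2$ and $Q\in\mathrm{O}(4)$.
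\end{theorem}

\begin{corollary}\label{cor}
Every smooth homotopically nontrivial map $u:\Sp^3\to\Sp^2$ satisfies
\[
\sup_{\Phi\in\mathrm{Conf}(\Sp^3)}E(u\circ\Phi)\ge8\pi^2 .
\]
Equality holds if and only if $u=R\circ\hopf\circ\Phi$ with $R$ a M\"obius transformation and $\Phi\in\mathrm{Conf}(\Sp^3)$.
\end{corollary}

The proof lifts $u$ to a map $\psi:\Sp^3\to\Sp^3\subset\C^2$, together with a potential $A$ of the pulled-back area form, and then lets $\psi$ and $A$ vary independently. This replaces $E$ by
\[
2\int_{\Sp^3}\Big(|\rd\psi-iA\psi|^2+\eps^2|\rd A|^2+\frac{(1-|\psi|^2)^2}{4\eps^2}\Big),\qquad\psi:\Sp^3\to\C^2 ,
\]
which has min-max critical points of Morse index at most $4$. If they remain compact as $\eps\to0$, the limit is a smooth harmonic map of index at most $4$, and Rivi\`ere \cite{Riv23} has classified such maps. Otherwise the energy concentrates. Since $\rd A$ is exact, it cannot concentrate at an isolated point singularity. It must do so along a line, and a sharp monotonicity formula shows that this costs at least $4\pi$ times the length of a great circle. That is again $8\pi^2$.

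Rivi\`ere's classification, an analogue of Urbano's theorem \cite{Urb90}, was the first step of his program. It was refined and extended to $\mathbb{CP}^n$ by Chen--Wang--Zhang \cite{CWZ26}. One aim of the program was the conjecture of \cite{Riv98} that $\hopf$ minimizes $\int|\rd u|^3$ among homotopically nontrivial maps. Wang--Zhang \cite{WZ26} proved that conjecture by a different route, through a sharp curl--Sobolev inequality. Corollary~\ref{cor} strengthens their lower bound for the $3$-energy, which follows from it by H\"older's inequality and conformal invariance. Karpukhin--Stern \cite{KS24} developed a min-max theory for harmonic maps in higher dimensions. It requires a target without stable minimal two-spheres, and they point out that it does not apply directly to Rivi\`ere's problem.

The functional above is the semilocal, or gauged linear sigma, model of the physics literature; see Schroers \cite{Sch96} for its relation to harmonic maps into $\Sp^2$ in the plane. With one Higgs field, Pigati--Stern \cite{PS21} used it to construct minimal submanifolds of codimension two. Our pointwise estimates follow theirs, which go back to Jaffe--Taubes \cite{JT80} in the plane. Our blow-up argument adapts the one of Lin \cite{Lin99} and Lin--Wang \cite{LW99}.

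Our second result concerns $\cY$, the space in which the conjecture is written in \cite{Riv23}. Let
\[
\sigma(x)\coloneqq x'/|x'|,\qquad x=(x',x_4)\in\Sp^3\subset\R^3\times\R .
\]
Then $\sigma\in\cY\setminus\cX$ and $E(\sigma)=4\pi^2$. Rivi\`ere \cite[Section~IV]{Riv23} proposed $\sigma$ as the candidate for realizing $W_3(\cY)$.

\begin{theorem}\label{thm:Y}
We have $W_3(\cY)=W_4(\cY)=4\pi^2$. Every optimal $3$-sweepout or $4$-sweepout in $\cY$ contains a map $\sigma\circ Q$ with $Q\in\mathrm{O}(4)$.
\end{theorem}

Thus the three-parameter prediction is correct, while the four-parameter conjecture is false if singularities of nonzero degree are allowed.

\medskip
\noindent\textit{Organization of the paper.}
Section~\ref{sec2} contains the optimal sweepouts, the results that we quote, and the two relaxed energies. In Section~\ref{sec3} we bound from below the energy of concentrating critical points. In Section~\ref{sec4} we convert sweepouts in $\cX$ into families of Higgs fields. Section~\ref{sec5} completes the proofs.

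\section{Preliminaries}\label{sec2}

\subsection{Conformal transformations and the upper bounds}

For $|a|<1$ in $\R^4$, set
\[
\Phi_a(x)\coloneqq(1-|a|^2)\frac{x+a}{|x+a|^2}+a .
\]
This is a conformal transformation of $\Sp^3$ with inverse $\Phi_{-a}$ and conformal factor $\ell_a=(1-|a|^2)/|x+a|^2$. As $a\to a_0\in\Sp^3$, it converges smoothly to the constant $a_0$ away from $-a_0$. Since $\int\ell_a^3=2\pi^2$, we get $\int\ell_a^2\to0$ as $|a|\to1$.

If $u$ is smooth, it follows that $E(u\circ\Phi_a)\to0$ and $\overline{u\circ\Phi_a}-u(a/|a|)\to0$, uniformly as $|a|\to1$. So if $u$ is also homotopically nontrivial, then
\begin{equation}\label{eq:canonical}
\B^4\ni a\mapsto u\circ\Phi_{ta}
\end{equation}
is a $4$-sweepout in $\cX$ for $t<1$ close to $1$.

\begin{lemma}\label{lem:upper}
For all M\"obius transformations $R$ and all $\Phi\in\mathrm{Conf}(\Sp^3)$ we have $E(R\circ\hopf\circ\Phi)\le8\pi^2$ and $E(\sigma\circ\Phi)\le4\pi^2$. Moreover, $W_4(\cX)\le8\pi^2$ and $W_3(\cY),W_4(\cY)\le4\pi^2$.
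\end{lemma}

\begin{proof}
Both maps are horizontally conformal, so the coarea formula expresses their energy as
\begin{equation}\label{eq:coarea}
E(u)=\int_{\Sp^2}\mathrm{length}\big(u^{-1}(y)\big)\,\rd y .
\end{equation}
The fibers of $R\circ\hopf\circ\Phi$ are circles. The fibers of $\sigma\circ\Phi$ over $y$ and $-y$ are complementary arcs of one circle. Every circle in $\Sp^3$ has length at most $2\pi$, which gives the energy bounds. Taking $u=\hopf$ in \eqref{eq:canonical} gives $W_4(\cX)\le8\pi^2$.

The family $b\mapsto\sigma\circ\Phi_b$, with $b\in\R^3\times\{0\}$ and $|b|<1$, is continuous in $\cY$ and $\mathrm O(3)$-equivariant. Let $b=tb_0$ with $|b_0|=1$ and $t\to1$. The mean value tends to $b_0$. The length of every fiber, except those over $\pm b_0$, tends to $0$, and so does the energy by \eqref{eq:coarea}. Hence $b\mapsto\sigma\circ\Phi_{tb}$ is a $3$-sweepout for $t$ close to $1$. Finally, the formula for $\hopf$ defines a map $\B^4\to\B^3$, and $a\mapsto\sigma\circ\Phi_{t\hopf(a)}$ is a $4$-sweepout in $\cY$.
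\end{proof}

\subsection{Harmonic maps}\label{sec:harmonic}

\begin{theorem}[Rivi\`ere {\cite[Theorem~1]{Riv23}}]\label{thm:Riv}
A smooth nonconstant harmonic map $u:\Sp^3\to\Sp^2$ of Morse index at most $4$ has the form $R\circ\hopf\circ Q$, with $R:\Sp^2\to\Sp^2$ holomorphic and $Q\in\mathrm O(4)$.
\end{theorem}

By \eqref{eq:coarea}, such a map has energy $8\pi^2\deg R\ge8\pi^2$. We also use the following standard facts.
\begin{enumerate}
\item[(F1)] A weakly harmonic map $v:\Sp^2\to\Sp^2$ is smooth, is holomorphic or antiholomorphic, and has energy $4\pi|\deg v|$ \cite{Hel02}. A smooth harmonic map $\R^2\to\Sp^2$ of finite energy extends to $\Sp^2$ \cite{SU81}.
\item[(F2)] A map $u\in\cY$ is \emph{stationary harmonic} if it is critical for variations of the target and of the domain. Such a map is smooth outside a closed set of zero one-dimensional Hausdorff measure. If $s\le1$ and $s^{-1}\int_{B_s(x)}|\rd u|^2$ is below a universal constant, then $u$ is smooth on $B_{s/4}(x)$, with $|\rd u|\le C/s$ there \cite{Eva91,Bet93,Sch84}.
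\end{enumerate}

\subsection{The relaxed energies}

Hermitian products are linear in the first variable. For a $\C^N$-valued function $\psi$ and a real $1$-form $A$ on $\Sp^3$, write
\[
D\psi=D_A\psi\coloneqq\rd\psi-iA\psi,\qquad F\coloneqq\rd A,\qquad J\coloneqq\im\ip{D\psi}{\psi},\qquad\lambda\coloneqq\frac{1-|\psi|^2}{2\eps^2},
\]
with $|F|^2=\sum_{i<k}F_{ik}^2$. Define
\[
\cE_\eps(\psi,A)\coloneqq\int_{\Sp^3}e,\qquad e\coloneqq\kappa\big(|D\psi|^2+\eps^2|F|^2+\eps^2\lambda^2\big).
\]
We treat two cases at once.
\begin{enumerate}
\item[(H)] \emph{The Higgs energy}, used for $\cX$. Here $\psi$ takes values in $\C^2$, and we set $\kappa=2$, $\Pi(\psi)=\hopf(\psi)/|\psi|$ with $\Pi(0)=0$, and $E_*=8\pi^2$. The energy is invariant under the gauge transformations $(\psi,A)\mapsto(e^{ih}\psi,A+\rd h)$. We let $\cH$ be the Hilbert space of $W^{1,2}$ pairs with $\rd^*A=0$.
\item[(G)] \emph{The Ginzburg--Landau energy} of Chen--Struwe \cite{CS89}, used for $\cY$. Here $\psi$ takes values in $\R^3\subset\C^3$ and $A=0$. We set $\kappa=\frac12$, $\Pi(\psi)=\psi$, $E_*=4\pi^2$ and $\cH=W^{1,2}(\Sp^3,\R^3)$.
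\end{enumerate}
In both cases $\Pi$ is a Lipschitz map into $\R^3$ with $|\Pi(\psi)|=|\psi|$, and
\begin{equation}\label{eq:Pi}
\tfrac12|\rd\Pi(\psi)|^2\le\kappa|D\psi|^2,\qquad\text{with equality if }|\psi|\equiv1\text{ and }J\equiv0 .
\end{equation}
In case (H), this holds because $\hopf$ doubles the length of horizontal vectors.

The functional $\cE_\eps$ is smooth on $\cH$. Its sublevel sets are bounded, since $\|A\|_{W^{1,2}}\le C\|\rd A\|_{L^2}$ for co-closed $A$. By Rellich's theorem, its gradient is a linear isomorphism plus a compact map. Hence it satisfies the Palais--Smale condition and has Fredholm Hessians. In case (H), gauge invariance shows that a critical point in $\cH$ is critical among all $W^{1,2}$ pairs, with the same Morse index. Critical points are smooth by elliptic regularity, and in both cases they solve
\begin{equation}\label{eq:EL}
D^*D\psi=\lambda\psi,\qquad\eps^2\rd^*F=J .
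\end{equation}
They will be produced by the following theorem; see also \cite[Chapter~10]{Gho93}.

\begin{theorem}[Lazer--Solimini \cite{LS88}]\label{thm:LS}
Let $f$ be a $C^2$ functional on a Hilbert space which satisfies the Palais--Smale condition and has Fredholm Hessians at its critical points. Let $\gamma_0$ be a continuous map from $\partial\B^k$ into the space, and let $c$ be the infimum of $\max f\circ\gamma$ over the continuous extensions $\gamma$ of $\gamma_0$ to $\B^k$. If $c>\max f\circ\gamma_0$, then $f$ has a critical point at level $c$ of Morse index at most $k$.
\end{theorem}

\section{The cost of concentration}\label{sec3}

\subsection{Pointwise estimates}

We write $\Delta=\dv\nabla$ on functions. The first equation in \eqref{eq:EL} gives
\begin{equation}\label{eq:lambda}
\eps^2\Delta\lambda=|\psi|^2\lambda-|D\psi|^2 .
\end{equation}

\begin{lemma}\label{lem:pointwise}
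Every critical point of $\cE_\eps$ satisfies $|\psi|\le1$ and $|F|\le\lambda$. The function $\tilde e\coloneqq|D\psi|^2+\eps^2\lambda^2$ satisfies $\kappa\tilde e\le e\le2\kappa\tilde e$ and $\Delta\tilde e\ge-32\tilde e^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:lambda}, $\lambda$ has no negative minimum, so $|\psi|\le1$. Let $\omega_{ik}\coloneqq2\im\ip{D_k\psi}{D_i\psi}$. Every $2$-form in dimension three is decomposable, so $|\omega|\le|D\psi|^2$. We have $\rd J=\omega-|\psi|^2F$. Hence \eqref{eq:EL} and the Weitzenb\"ock formula on $\Sp^3$ give
\[
\eps^2(\nabla^*\nabla+2)F=\omega-|\psi|^2F .
\]
Where $F\ne0$, Kato's inequality and \eqref{eq:lambda} imply
\[
\eps^2\Delta(|F|-\lambda)\ge|\psi|^2(|F|-\lambda)+2\eps^2|F| .
\]
So $|F|-\lambda$ has no positive maximum, and $|F|\le\lambda$.

Commuting derivatives in \eqref{eq:EL} gives the Bochner formula
\[
\tfrac12\Delta|D\psi|^2=|\nabla D\psi|^2+(2-\lambda)|D\psi|^2-2\ip F\omega+\eps^2|\rd\lambda|^2+\eps^{-2}|J|^2\ge-3\lambda|D\psi|^2 .
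\]
Together with \eqref{eq:lambda}, this yields $\frac12\Delta\tilde e\ge|\psi|^2\lambda^2-4\lambda|D\psi|^2$. If $|\psi|^2\ge\frac12$, the right-hand side is at least $-8|D\psi|^4$. Otherwise $\lambda\le4\eps^2\lambda^2\le4\tilde e$, and it is at least $-16\tilde e^2$.
\end{proof}

\subsection{The monotonicity formula}

Define the symmetric tensors
\[
q_{ik}\coloneqq\kappa\Big(\re\ip{D_i\psi}{D_k\psi}+\eps^2\sum_lF_{il}F_{kl}\Big),\qquad T\coloneqq e\,g-2q .
\]
The stress-energy tensor $T$ is divergence free by \eqref{eq:EL}. We have $q\ge0$, and Lemma~\ref{lem:pointwise} gives
\[
\xi\coloneqq e-\tr q=\kappa\eps^2(\lambda^2-|F|^2)\in[0,e],\qquad\tau\coloneqq\tr T=e+2\xi\in[e,3e].
\]
Fix $x\in\Sp^3$, and let $r$ be the distance from $x$. For $0<s\le1$ set
\[
\Theta(x,s)\coloneqq\frac1\pi\int_{B_s(x)}\Big(1+\frac{(\pi-s)\cos r}{\sin s}\Big)\tau,\qquad p(r)\coloneqq1+(\pi-r)\cot r .
\]
The ratio of $\Theta(x,s)$ to $s^{-1}\int_{B_s(x)}\tau$ is $1+O(s^2)$ and is bounded below by a positive constant. Also $p>0$ on $(0,\pi)$, and $p(r)\ge1/r$ on $(0,1]$.

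\begin{lemma}\label{lem:mono}
Every critical point satisfies
\begin{equation}\label{eq:mono}
\pi\,\Theta(x,s)+2\int_{\Sp^3\setminus B_s(x)}p(r)\,(\xi+q_{rr})=\int_{\Sp^3}\tau .
\end{equation}
In particular, $\Theta(x,s)$ is nondecreasing in $s$.
\end{lemma}

\begin{proof}
For $Z=f(r)\partial_r$ we have $\ip T{\nabla Z}=f'\tau+2(f\cot r-f')(\xi+q_{rr})$. Take $f=(\pi-s)\sin r/\sin s$ for $r\le s$, and $f=\pi-r$ for $r\ge s$. Then $Z$ is Lipschitz on $\Sp^3$, and $\int\ip T{\nabla Z}=0$ is \eqref{eq:mono}.
\end{proof}

\begin{lemma}\label{lem:reg}
There are universal constants $\eta_0,C>0$ with the following property. If a critical point satisfies $\int_{B_s(x)}e\le\eta_0s$ with $s\le1$, then $e\le Cs^{-2}$ on $B_{s/4}(x)$.
\end{lemma}

\begin{proof}
We use Schoen's argument \cite{Sch84}. Let $y$ maximize $(s/2-\dist(x,\cdot))^2\tilde e$ on $\bar B_{s/2}(x)$. We may assume that the maximum is positive. Write $\delta=s/2-\dist(x,y)$ and $\tilde e(y)=t^{-2}$. If $\delta\ge2t$, then $\tilde e\le4t^{-2}$ on $B_t(y)$, so $\Delta\tilde e\ge-128t^{-2}\tilde e$ there. The mean value inequality and Lemma~\ref{lem:mono} then give
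\[
c\le t^{-1}\int_{B_t(y)}e\le Cs^{-1}\int_{B_{s/2}(y)}e\le C\eta_0 .
\]
This is impossible for small $\eta_0$. Hence $\delta<2t$, and $\tilde e\le64s^{-2}$ on $B_{s/4}(x)$.
\end{proof}

\subsection{Limits with bounded energy density}

If the metric is multiplied by $t^{-2}$, a solution of \eqref{eq:EL} becomes a solution with parameter $\eps/t$. The bounds $|\psi|\le1$ and $|F|\le\lambda$, and the ratios $s^{-1}\int_{B_s}e$, are preserved.

\begin{lemma}\label{lem:compact}
Let $(\psi_j,A_j)$ be critical points, possibly rescaled, on an open set where the metrics converge smoothly. Assume that their parameters $\eps_j$ tend to $\eps\in[0,\infty]$ and that $e_j$ is locally bounded. Then a subsequence converges locally, up to gauge, to a pair $(\psi,A)$ in $C^1\times C^0$, and $e_j$ converges locally uniformly. Moreover:
\begin{enumerate}
\item If $\eps=0$, then $|\psi|=1$, $J=0$, and $u=\Pi(\psi)$ is a smooth harmonic map. The functions $\lambda_j$ are locally bounded and converge weakly to $|D\psi|^2$. Locally uniformly, $e_j\to\frac12|\rd u|^2$, $q_j\to\frac12u^*g_{\Sp^2}$ and $\xi_j\to0$.
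\item If $0<\eps<\infty$, the convergence is smooth.
\item If $\eps=\infty$ and the limit domain is the Euclidean space $\R^3$, then $e_j\to0$.
\end{enumerate}
If the domain is $\Sp^3$ and $\rd^*A_j=0$, no change of gauge is needed.
\end{lemma}

\begin{proof}
We first bound $\lambda_j$. For $\eps>0$ we use $\lambda_j\le1/(2\eps_j^2)$. For $\eps=0$, the bound on $e_j$ gives $|\psi_j|\to1$ locally uniformly. Let $\zeta$ be a cutoff function. At a positive maximum of $\zeta^2\lambda_j$ we have $\zeta^2\Delta\lambda_j\le C\lambda_j$. By \eqref{eq:lambda}, $\zeta^2(\lambda_j/2-C)\le C\eps_j^2\lambda_j\le C$ at that point. Thus $\lambda_j$ is locally bounded in all cases, and so is $F_j$.

In a Coulomb gauge, $A_j$ is locally bounded in $W^{1,6}$. By \eqref{eq:EL}, $\psi_j$ is locally bounded in $W^{2,6}$. This gives the convergence, and (2) follows by bootstrapping.

In (1), passing to the limit in \eqref{eq:EL} and \eqref{eq:lambda} gives $J=0$, $\lambda_j\rightharpoonup|D\psi|^2$ and $D^*D\psi=|D\psi|^2\psi$. In case (G) this is the harmonic map equation. In case (H) we have $D_k\psi\perp\psi$. The projection $P=\psi\psi^*$, which is an affine function of $u$, satisfies
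\[
\Delta P=-2|D\psi|^2P+2\sum_kD_k\psi\,(D_k\psi)^* .
\]
Hence $[\Delta P,P]=0$, that is, $u\times\Delta u=0$. So $u$ is harmonic, and it is smooth because it is $C^1$. The remaining limits follow from \eqref{eq:Pi} and the bound on $\lambda_j$.

In (3), we have $\lambda_j\to0$ and $\eps_j^2|F_j|^2\le\eps_j^2\lambda_j^2\to0$. So on each ball $B_L$ the limit is gauge equivalent to a harmonic function bounded by $1$. Therefore $\lim e_j\le CL^{-2}$ on $B_{L/2}$ for every $L$.
\end{proof}

\begin{lemma}\label{lem:planar}
Let $0<\eps<\infty$. Let $(\psi,A)$ be a smooth solution of \eqref{eq:EL} on $\R^2\times\R=\{(y,t)\}$ with $|\psi|\le1$, $|F|\le\lambda$ and $q(\partial_t,\partial_t)=0$. If $0<\int_{\R^2}e\,\rd y<\infty$, then $\int_{\R^2}e\,\rd y\ge4\pi$.
\end{lemma}

\begin{proof}
In a gauge with $A(\partial_t)=0$, the solution does not depend on $t$. The restriction of $T$ to $\R^2$ is divergence free and has trace $2\xi$. Let $\zeta$ be a standard cutoff function and $\zeta_L(y)=\zeta(y/L)$. Testing with $\zeta_L(y)y$ and letting $L\to\infty$ gives $\xi=0$, that is, $|F|=\lambda$.

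If $\lambda\equiv0$, then $e\equiv0$ by \eqref{eq:lambda}. So $\lambda>0$ everywhere, by the strong maximum principle. Hence we are in case (H), and $F=\pm\lambda\,\rd y_1\wedge\rd y_2$ with a fixed sign. By \eqref{eq:lambda},
\[
\tfrac12e=|D\psi|^2+2\eps^2\lambda^2=\lambda-\eps^2\Delta\lambda .
\]
Since $\lambda\in L^2$ and $\|\Delta\zeta_L\|_{L^2}\to0$, we obtain $\int e=2\int\lambda$.

Choose $L_i\to\infty$ with $L_i\int_{|y|=L_i}e\to0$. Then $\int_{|y|=L_i}|D\psi|\to0$, and $|\psi|\ge\frac12$ at some point of the circle for large $i$. So the holonomy $\exp(\pm i\int_{|y|<L_i}\lambda)$ tends to $1$. It follows that $\int\lambda$ is a positive multiple of $2\pi$.
\end{proof}

\subsection{The density at a concentration point}

\begin{proposition}\label{prop:conc}
Let $(\psi_j,A_j)$ be critical points of $\cE_{\eps_j}$ with $\eps_j\to0$, and assume that $e_j$ converges weakly to a finite measure $\mu$. Set
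\[
\Sigma\coloneqq\{x:\mu(\bar B_s(x))\ge\eta_0s\text{ for all }0<s\le1\},\qquad\theta(x)\coloneqq\liminf_{s\to0}\frac{\mu(\bar B_s(x))}s .
\]
Then $e_j$ is locally bounded on $\Sp^3\setminus\Sigma$, and every $x\in\Sigma$ satisfies
\[
E_*\le\pi\,\theta(x)\le\mu(\Sp^3).
\]
\end{proposition}

\begin{proof}
The set $\Sigma$ is closed, and the first assertion is Lemma~\ref{lem:reg}. We pass to subsequences without further comment.

\smallskip\noindent\emph{Step 1. The upper bound.}
Let $\xi_\infty$ be the weak limit of $\xi_j$. By Lemma~\ref{lem:compact}(1), it is supported in $\Sigma$. By \eqref{eq:mono}, $\int p(\dist(x,y))\,\rd\xi_\infty(y)\le C$ for every $x$. On the other hand, $\int p(\dist(x,y))\,\rd\mu(x)=\infty$ for every $y\in\Sigma$. Tonelli's theorem gives $\xi_\infty=0$, so $\tau_j\rightharpoonup\mu$. Now \eqref{eq:mono} gives $\pi\theta(x)\le\mu(\Sp^3)$.

Fix $x\in\Sigma$ and write $\theta=\theta(x)$. We will rescale the sequence several times, in normal coordinates at $x$, with centers tending to $x$ and scales tending to $0$. The metrics then converge smoothly to the Euclidean one. If $x_j\to x$ and $s_j\to0$, monotonicity gives
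\[
\limsup_js_j^{-1}\int_{B_{s_j}(x_j)}e_j\le\limsup_j\Theta_j(x_j,s)\le(1+Cs^2)\frac{\mu(\bar B_s(x))}s
\]
for each $s\le1$. Hence every limit $\nu$ of rescaled energy measures satisfies
\begin{equation}\label{eq:growth}
\nu(B_s(y))\le\theta s\qquad\text{for all }y\in\R^3,\ s>0 .
\end{equation}
By Lemma~\ref{lem:reg}, the rescaled densities are locally bounded outside
\[
\Sigma(\nu)\coloneqq\{y:\nu(\bar B_s(y))\ge\eta_0s\text{ for all }s>0\}.
\]

\smallskip\noindent\emph{Step 2. The tangent cone.}
Let $\mu_{\rm rad}$ be the weak limit of $(q_j)_{rr}$. By \eqref{eq:mono}, $\int p(r)\,\rd\mu_{\rm rad}<\infty$, so $\mu_{\rm rad}(\bar B_s(x))=o(s)$. Rescale at $x$, with scales tending to $0$ slowly enough. We obtain a sequence on $\R^3$, with parameters still tending to $0$, such that
\[
e_j\rightharpoonup\nu,\qquad\nu(\bar B_1)\ge\eta_0,\qquad\xi_j+(q_j)_{rr}\to0\quad\text{in }L^1_{\rm loc}.
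\]
Test $\dv T_j=0$ with $\varphi(y)y$, and apply the Cauchy--Schwarz inequality to $q_j$. This gives $\int(\varphi+y\cdot\nabla\varphi)\,\rd\nu=0$ for all $\varphi\in C_c^\infty(\R^3)$. So $\nu$ is homogeneous of degree one, and $\Sigma(\nu)$ is a cone.

Suppose first that $\Sigma(\nu)\subset\{0\}$. By Lemma~\ref{lem:compact}(1), $\Pi(\psi_j)$ converges in $C^1_{\rm loc}(\R^3\setminus\{0\})$ to a harmonic map $u(y)=v(y/|y|)$. By \eqref{eq:growth}, $\nu$ has no atom, so $\nu=\frac12|\rd u|^2\,\rd y$. Then (F1) gives
\[
\theta\ge\nu(B_1)=4\pi|\deg v|>0 .
\]
In case (G), this is the required bound. In case (H), $v$ is the uniform limit of the maps $\hopf(\psi_j/|\psi_j|)$ restricted to $\Sp^2$. These factor through $\Sp^3$, so $\deg v=0$, a contradiction.

It remains to show that $\theta\ge8\pi$ whenever $\Sigma(\nu)$ contains a ray.

\smallskip\noindent\emph{Step 3. Reduction to a line.}
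Use coordinates $(y,t)\in\R^2\times\R$ in which the ray passes through $(0,1)$. Within distance $s<\frac12$ of this point we have $q_j(\partial_t,\partial_t)\le2(q_j)_{rr}+Cs^2e_j$. Rescale at $(0,1)$, again slowly enough. We obtain a sequence with
\[
e_j\rightharpoonup\nu',\qquad0\in\Sigma(\nu'),\qquad q_j(\partial_t,\partial_t)\to0\quad\text{in }L^1_{\rm loc}.
\]
Testing $\dv T_j=0$ with $\varphi\,\partial_t$ shows that $\nu'=m'\otimes\rd t$ for a measure $m'$ on $\R^2$. Since $0\in\Sigma(\nu')$, we have $m'(\{0\})\ge\eta_0/2$. Denote discs in $\R^2$ by $\mathbb D_s(y)$. Fix $\delta>0$ with $m'(\mathbb D_{3\delta}(0)\setminus\{0\})<\eta_0/2$. Then $e_j$ is locally bounded on $\{0<|y|\le2\delta\}$.

\smallskip\noindent\emph{Step 4. A planar bubble.}
Put $g_j(t)=\int_{\mathbb D_{2\delta}(0)}q_j(\partial_t,\partial_t)\,\rd y$. The weak-type estimate for the maximal function provides $t_j\in(-1,1)$ with
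\begin{equation}\label{eq:slice}
\sup_{0<s<1}\frac1s\int_{t_j-s}^{t_j+s}g_j\to0 .
\end{equation}
Consider
\[
N_j(s)\coloneqq\max_{|y|\le\delta}\frac1s\int_{\mathbb D_s(y)\times(t_j-s,t_j+s)}e_j .
\]
For fixed $j$, this function is continuous and tends to $0$ with $s$. For fixed $s$, we have $\liminf_jN_j(s)\ge2m'(\{0\})\ge\eta_0$. So there are $s_j\to0$ with $N_j(s_j)=\eta_0/2$. Let $y_j$ attain this maximum. By the last assertion of Step~3, $y_j\to0$.

Rescale at $(y_j,t_j)$ with scale $s_j$. By \eqref{eq:slice}, we still have $q_j(\partial_t,\partial_t)\to0$ in $L^1_{\rm loc}$. So the limit measure has the form $\nu''=m\otimes\rd t$. The choice of $s_j$ and $y_j$ gives
\[
m(\bar{\mathbb D}_1(0))\ge\eta_0/4,\qquad m(\mathbb D_1(y))\le\eta_0/4\quad\text{for all }y\in\R^2 .
\]
Every closed ball of radius $\frac12$ therefore has $\nu''$-measure at most $\eta_0/4$. Hence $\Sigma(\nu'')=\emptyset$, and Lemma~\ref{lem:compact} applies on all of $\R^3$. By \eqref{eq:growth},
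\[
0<2m(\R^2)=\lim_{L\to\infty}L^{-1}\nu''(B_L)\le\theta .
\]
Since $m\ne0$, alternative (3) of that lemma is excluded. In alternative (1), $m(\R^2)$ is the energy of a nonconstant harmonic map $\R^2\to\Sp^2$, so $m(\R^2)\ge4\pi$ by (F1). In alternative (2), the same bound follows from Lemma~\ref{lem:planar}. Thus $\theta\ge8\pi$.
\end{proof}

For the equality cases we need the same density bound for a single harmonic map.

\begin{lemma}\label{lem:stationary}
Let $u\in\cY$ be stationary harmonic and singular at $x$. Then the density $\theta(x)=\lim_{s\to0}(2s)^{-1}\int_{B_s(x)}|\rd u|^2$ satisfies
\begin{equation}\label{eq:mono0}
\pi\,\theta(x)+\int_{\Sp^3}p(r)\,|\partial_ru|^2=E(u).
\end{equation}
Moreover $\theta(x)\ge4\pi$, and $\theta(x)\ge8\pi$ if $u\in\cX$.
\end{lemma}

\begin{proof}
Put $e=\frac12|\rd u|^2$, $q=\frac12u^*g_{\Sp^2}$ and $\xi=0$. Stationarity says that $\dv T=0$. So \eqref{eq:mono} holds, and letting $s\to0$ gives \eqref{eq:mono0}.

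Now repeat the proof of Proposition~\ref{prop:conc} for the constant sequence $u$. Lemma~\ref{lem:reg} is replaced by (F2), which also shows that $x\in\Sigma$. Lemma~\ref{lem:compact} is replaced by the compactness of harmonic maps with bounded gradient. Two points used smoothness.

In Step~4, almost every slice $\{t=\text{const}\}$ misses the singular set, by (F2). We choose $t_j$ among these slices, so that $N_j(s)\to0$ as $s\to0$.

In Step~2, we need $\deg v=0$ when $u\in\cX$. By Fubini's theorem, the restriction of $u$ to almost every sphere centered at $x$ is a $W^{1,2}$-limit of smooth null-homotopic maps. The degree integral is continuous in $W^{1,2}(\Sp^2,\Sp^2)$. So $u$ has degree zero on every such sphere near which it is smooth, and $\deg v=0$.
\end{proof}

\section{From sweepouts to Higgs fields}\label{sec4}

\begin{proposition}\label{prop:relax}
Let $a\mapsto u_a$ be a continuous map from $\B^k$ into $\cX$ in case {\rm(H)}, or into $\cY$ in case {\rm(G)}. There are continuous maps $\gamma^\eps=(\psi^\eps,A^\eps):\B^k\to\cH$ such that, uniformly in $a$ as $\eps\to0$,
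\[
\cE_\eps(\gamma_a^\eps)\le E(u_a)+o(1),\qquad\fint_{\Sp^3}\Pi(\psi_a^\eps)=\bar u_a+o(1).
\]
\end{proposition}

\begin{proof}
In case (G), take $\psi_a^\eps=u_a$. In case (H), the curvature of a lift is only integrable. We therefore mollify the lift and then truncate it with a maximal function.

\smallskip\noindent\emph{Step 1. Lifts.}
We use lifts in Coulomb gauge, as in Hardt--Rivi\`ere \cite{HR03}. Let $P_u$ be the orthogonal projection of $\C^2$ onto the line containing $\hopf^{-1}(u)$. A smooth map $u$ has a smooth lift $\psi:\Sp^3\to\Sp^3$, because $H^2(\Sp^3;\mathbb Z)=0$. For $A=\im\ip{\rd\psi}\psi$ and a suitable orientation of $\Sp^2$,
\[
D_A\psi=(\rd P_u)\psi,\qquad|D_A\psi|=\tfrac12|\rd u|,\qquad\rd A=F_u\coloneqq\tfrac12u^*\mathrm{vol}_{\Sp^2}.
\]
After a change of gauge, $A=A_u\coloneqq\rd^*GF_u$, where $G$ is the Green operator on $2$-forms. Both $F_u$ and $A_u$ depend continuously in $L^1$ on $u\in\cY$. Hence $\rd A_u=F_u$ for every $u\in\cX$.

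Call $\psi\in W^{1,1}(\Sp^3,\Sp^3)$ a \emph{lift} of $u\in\cX$ if $\hopf\circ\psi=u$ and $\rd\psi=(\rd P_u+iA_u)\psi$. If $u_j\to u$ in $\cX$, then any lifts of $u_j$ are bounded in $W^{1,1}$, and a subsequence converges in $L^1$ to a lift of $u$. In particular, every $u\in\cX$ has a lift. Since $P_u(\rd P_u)P_u=0$, two lifts of $u$ satisfy $\rd\ip{\psi_1}{\psi_2}=0$. So they differ by a constant phase.

Let $\psi_0$ be a lift of $u_{a_0}$. For $a$ near $a_0$, exactly one lift $\psi$ of $u_a$ has $\int\ip\psi{\psi_0}>0$, and it depends continuously on $a$. The lifts therefore form a circle bundle over $\B^k$. A section gives lifts $\psi_a$ that are continuous in $L^1$. We drop the index $a$ until Step~4.

\smallskip\noindent\emph{Step 2. Mollification.}
View $\Sp^3$ as the unit quaternions. For $z\in\R^3=\im\mathbb H$, let $T_z(x)=xe^z$. This isometry is the time-one flow of $Z(x)=xz$. For a form $\alpha$, set $I_z\alpha=\int_0^1T_{tz}^*(\iota_Z\alpha)\,\rd t$. Cartan's formula gives
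\begin{equation}\label{eq:Cartan}
T_z^*\alpha-\alpha=\rd I_z\alpha+I_z\rd\alpha .
\end{equation}
Let $\rho$ be a smooth probability density supported in the unit ball of $\R^3$, and let $\rho_\eps(z)=\eps^{-3}\rho(z/\eps)$. The operator $S\alpha=\int\rho_\eps(z)T_z^*\alpha\,\rd z$ is smoothing and commutes with $\rd$. Put
\[
f=|\rd u|^2,\qquad f_\eps(x)=\fint_{B_{3\eps}(x)}f,\qquad\vartheta=\eps^2f_\eps .
\]
Define
\[
A'=SA_u,\qquad\varphi=\int\rho_\eps\,I_zA_u\,\rd z,\qquad\beta=\int\rho_\eps\,I_zF_u\,\rd z,\qquad\psi'=e^{i\varphi}\psi .
\]
By \eqref{eq:Cartan}, $A'=A_u+\rd\varphi+\beta$. So $\varphi\in W^{1,1}$ and $|D_{A'}\psi'|\le\frac12|\rd u|+|\beta|$. Since $|F_u|\le f$,
\begin{equation}\label{eq:beta}
\sup_{B_{2\eps}(x)}|\rd A'|\le Cf_\eps(x),\qquad\fint_{B_\eps(x)}|\beta|\le C\eps f_\eps(x).
\end{equation}

Now average $\psi'$ using the parallel transport of $A'$:
\[
\psi''(x)=\int\rho_\eps(z)w_x(z)\,\rd z,\qquad w_x(z)=e^{-iI_zA'(x)}\psi'(xe^z).
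\]
The function $\psi''$ is smooth and $|\psi''|\le1$. By \eqref{eq:Cartan},
\[
D_{A'}\psi''=\int\rho_\eps\,e^{-iI_zA'}\big(T_z^*(D_{A'}\psi')+i(I_z\rd A')\,T_z^*\psi'\big)\,\rd z .
\]
Hence \eqref{eq:beta} gives
\begin{equation}\label{eq:Dpsi}
|D_{A'}\psi''|\le\tfrac12S|\rd u|+C\eps f_\eps .
\end{equation}

Suppose that $\vartheta(x)\le1$. The function $w_x$ is $\psi'$ written in the radial gauge of $A'$ at $x$. In this gauge the connection form is bounded by $C\eps f_\eps(x)$ on $\{|z|<\eps\}$. So $\eps\fint_{|z|<\eps}|\nabla w_x|\le C\vartheta(x)^{1/2}$ by \eqref{eq:beta}. The Sobolev--Poincar\'e inequality yields
\[
\fint_{|z|<\eps}|w_x-\psi''(x)|^{3/2}\le C\vartheta(x)^{3/4}.
\]
Since $|w_x|=1$ and $\Pi(w_x(z))=u(xe^z)$, we obtain at $x$
\begin{equation}\label{eq:good1}
1-|\psi''|^2=\int\rho_\eps|w_x-\psi''|^2\,\rd z\le C\vartheta^{3/4},\qquad|\Pi(\psi'')-Su|\le C\vartheta^{1/2}.
\end{equation}
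Combining \eqref{eq:beta}, \eqref{eq:Dpsi} and \eqref{eq:good1}, the energy density of $(\psi'',A')$ satisfies
\begin{equation}\label{eq:good2}
e\le\tfrac12Sf+Cf_\eps\vartheta^{1/2}\qquad\text{on }\{\vartheta\le1\}.
\end{equation}

\smallskip\noindent\emph{Step 3. Truncation.}
Let $M(x)=\eps^2\sup_{s\ge\eps}\fint_{B_s(x)}f$. Then $M\ge\vartheta$. There is $C_0>1$ such that $M(x)\le C_0M(y)$ whenever $\dist(x,y)\le2\eps$. Set $\Omega=\{M\ge1/C_0\}$. The functions $|\rd u_a|^2$ form a compact subset of $L^1$, so the weak-type estimate gives
\[
|\Omega|\le C\eps^2\int_{\{f>c\eps^{-2}\}}f=o(\eps^2)\qquad\text{uniformly in }a .
\]
Fix a continuous $\chi_0:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\chi=S(\chi_0\circ M)$, and let $K$ be its support. Then $|\rd\chi|\le C/\eps$, we have $M\le2C_0$ on $K$, and $\chi=1$ near every point outside $\Omega$. In particular, $\delta(x)\coloneqq\dist(x,K)\le1$ for small $\eps$.

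Consider the uniformly Lipschitz maps $\Psi_z(x)=xe^{\delta(x)z}$ for $|z|\le1$, and define
\[
A''=\int\rho(z)\,\Psi_z^*A'\,\rd z\in L^\infty,\qquad\text{so that}\qquad\rd A''=\int\rho(z)\,\Psi_z^*\rd A'\,\rd z .
\]
Almost everywhere on $K$ we have $A''=A'$ and $\rd A''=\rd A'$. For $x\notin K$, let $y\in K$ be a nearest point. Then
\[
|\rd A''(x)|\le C\fint_{B_{\delta(x)}(x)}|\rd A'|\le C\eps^{-2}M(y)\le C\eps^{-2}.
\]
The middle inequality is \eqref{eq:beta} if $\delta(x)\le\eps$. Otherwise it follows from $\int_{B_{\delta(x)}(x)}|\rd A'|\le\int_{B_{3\delta(x)}(y)}f$. Using \eqref{eq:beta} and \eqref{eq:Dpsi} on $K$, we see that the energy density of $(\chi\psi'',A'')$ is at most $C\eps^{-2}$ almost everywhere. Outside $\Omega$ it satisfies \eqref{eq:good2}. Therefore
\[
\cE_\eps(\chi\psi'',A'')\le E(u)+C\int f_\eps\min\{1,\eps f_\eps^{1/2}\}+C\eps^{-2}|\Omega|=E(u)+o(1).
\]
The error is uniform in $a$, because the functions $f_\eps$ are equi-integrable. Similarly, \eqref{eq:good1} and $\int Su=\int u$ give $\fint\Pi(\chi\psi'')=\bar u+o(1)$.

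\smallskip\noindent\emph{Step 4. Continuity.}
Fix $\eps$. By construction, $a\mapsto\chi_a\psi_a''$ is continuous in $C^1$. Hence the last energy bound persists, with an extra error $\eps$, for the pair $(\chi_a\psi''_a,A''_{a_0})$ when $a$ is near $a_0$. Choose a finite partition of unity $(\zeta_l)$ on $\B^k$, subordinate to such neighborhoods of points $a_l$. The functional $\cE_\eps$ is convex in $A$, so the bound holds for $(\chi_a\psi_a'',\sum_l\zeta_l(a)A''_{a_l})$ for all $a$.

By the Hodge decomposition, $A''_{a_l}=\alpha_l+\rd h_l$, with $\alpha_l\in W^{1,2}$ co-closed and $h_l\in W^{1,6}$. The gauge equivalent family
\[
\gamma^\eps_a=\Big(e^{-i\sum_l\zeta_l(a)h_l}\chi_a\psi_a'',\ \sum_l\zeta_l(a)\alpha_l\Big)
\]
is continuous in $\cH$ and has both required properties.
\end{proof}

\section{The widths and the optimal sweepouts}\label{sec5}

In this section $\cZ=\cX$ in case (H), $\cZ=\cY$ in case (G), and $k\in\{3,4\}$.

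\subsection{The lower bounds}

\begin{proposition}\label{prop:lower}
Every $k$-sweepout in $\cZ$ satisfies $\max_aE(u_a)\ge E_*$.
\end{proposition}

\begin{proof}
Take $\gamma^\eps$ from Proposition~\ref{prop:relax}. Let $c_\eps$ be the min-max value of $\cE_\eps$ over the continuous extensions of $\gamma^\eps|_{\partial\B^k}$. Then $c_\eps\le\max_aE(u_a)+o(1)$.

For small $\eps$, the map $a\mapsto\fint\Pi(\psi^\eps_a)$ from $\partial\B^k$ to $\R^3\setminus\{0\}$ is homotopically nontrivial. So every extension contains a pair with $\int\Pi(\psi)=0$. For this pair, \eqref{eq:Pi} and the Poincar\'e inequality give
\[
\cE_\eps(\psi,A)\ge\frac32\int|\psi|^2\ge3\pi^2-C\eps\,\cE_\eps(\psi,A)^{1/2}.
\]
Hence $\liminf c_\eps\ge3\pi^2>\max_{\partial\B^k}E(u_a)$. By Theorem~\ref{thm:LS}, for small $\eps$ there is a critical point at level $c_\eps$ of index at most $4$.

Choose such critical points $(\psi_j,A_j)$, with $\eps_j\to0$ and $e_j\rightharpoonup\mu$. It suffices to prove that $\mu(\Sp^3)=\lim c_{\eps_j}\ge E_*$. If $\Sigma\neq\emptyset$, this is Proposition~\ref{prop:conc}.

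If $\Sigma=\emptyset$, then Lemma~\ref{lem:compact}(1) applies on all of $\Sp^3$. It gives a limit $(\psi,A)$ with $\psi\in W^{2,6}$, and a smooth harmonic map $u=\Pi(\psi)$ with $E(u)=\mu(\Sp^3)\ge3\pi^2$. We claim that $u$ has index at most $4$. Theorem~\ref{thm:Riv} then gives $\mu(\Sp^3)\ge8\pi^2\ge E_*$.

The coefficient of $t^2$ in $\kappa^{-1}\cE_{\eps_j}(\psi_j+t\phi,A_j+t\alpha)$ is
\begin{align*}
\mathcal Q_j(\phi,\alpha)=\int\Big(&|D_{A_j}\phi-i\alpha\psi_j|^2-2\re\ip{D_{A_j}\psi_j}{i\alpha\phi}-\lambda_j|\phi|^2\\
&+\eps_j^2|\rd\alpha|^2+\eps_j^{-2}\big(\re\ip\phi{\psi_j}\big)^2\Big).
\end{align*}
Let $V$ be a smooth section of $u^*T\Sp^2$. Let $\phi$ be the unique field with $\ip\phi\psi=0$ and $\rd\Pi_\psi(\phi)=V$. Set
\[
\psi_t=\frac{\psi+t\phi}{|\psi+t\phi|},\qquad A_t=\im\ip{\rd\psi_t}{\psi_t},\qquad\alpha=\frac{\rd}{\rd t}\Big|_{t=0}A_t\in W^{1,2}.
\]
The pair $(\phi,\alpha)$ is linear in $V$, and equals $(V,0)$ in case (G). Since $J=0$, we have $A_0=A$, and the second derivative of $A_t$ does not contribute to the expansion of $\int|D_{A_t}\psi_t|^2$ at order $t^2$. By \eqref{eq:Pi}, the coefficient of $t^2$ in $\kappa^{-1}E(\Pi(\psi_t))$ is therefore
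\[
\mathcal Q(V)=\int\Big(|D\phi-i\alpha\psi|^2-2\re\ip{D\psi}{i\alpha\phi}-|D\psi|^2|\phi|^2\Big).
\]
Put $\phi_j=\phi-|\psi_j|^{-2}\re\ip\phi{\psi_j}\,\psi_j$. Then $\re\ip{\phi_j}{\psi_j}=0$ and $\phi_j\to\phi$ in $C^1$. Lemma~\ref{lem:compact}(1) gives $\mathcal Q_j(\phi_j,\alpha)\to\mathcal Q(V)$. If $\mathcal Q$ were negative definite on a five-dimensional space, then so would be $\mathcal Q_j$ for large $j$. This contradicts the index bound and proves the claim.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:X} and~\ref{thm:Y}}

Lemma~\ref{lem:upper} and Proposition~\ref{prop:lower} give the values of the three widths. It remains to describe the optimal sweepouts.

\begin{lemma}\label{lem:deform}
An optimal $k$-sweepout in $\cZ$ contains a stationary harmonic map of energy $E_*$ which is either singular, or smooth and of index at most $4$.
\end{lemma}

\begin{proof}
Let $V:\Sp^3\to\R^3$ be smooth with $|V|<1$, and let $Z$ be a smooth vector field on $\Sp^3$ with time-one flow $\varphi_Z$. Set
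\[
u^{V,Z}=\frac{u+V}{|u+V|}\circ\varphi_Z .
\]
This operation is continuous and preserves $\cZ$. On a finite-dimensional space of pairs $(V,Z)$, a change of variables shows that $E(u^{V,Z})$ is smooth near $0$, with derivatives continuous in $u$.

Suppose that the lemma fails. The set $\{a:E(u_a)=E_*\}$ is compact and misses $\partial\B^k$. We can cover it by finitely many open balls $O_l$, with closures in the interior of $\B^k$, each of one of the following types.
\begin{enumerate}
\item[(i)] The first variation of $E$ at $u_a$ in a fixed direction $(V,Z)$ is negative for all $a\in\bar O_l$.
\item[(ii)] The Hessian of $V\mapsto E(u_a^{V,0})$ at $0$ is negative definite on a fixed five-dimensional space for all $a\in\bar O_l$.
\end{enumerate}
Let $\zeta(a)=\dist(a,\B^k\setminus O_l)$, and let $t>0$ be small. In type (i), we deform $u_a$ by $t\zeta(a)(V,Z)$. In type (ii), we identify the space with $\R^5$. There are $c>0$ and a continuous map $v:\bar O_l\to\R^5$ such that, for small $V$,
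\[
E(u_a^{V,0})\le E(u_a)+v(a)\cdot V-c|V|^2 .
\]
Since $k<5$, general position gives a continuous map $v':O_l\to\R^5\setminus\{0\}$ with $|v'-v|<ct\zeta/2$. We deform $u_a$ by $V=-t\zeta v'/|v'|$. This lowers its energy by at least $ct^2\zeta^2/2$.

In both types the deformation is arbitrarily small, is trivial outside $O_l$, and strictly lowers the energy at every point of $O_l$. Conditions (i) and (ii) are open, so we can treat the balls one after another. The result is a sweepout with maximal energy below $E_*$. This contradicts Proposition~\ref{prop:lower}.
\end{proof}

Let $u$ be the map given by Lemma~\ref{lem:deform}. If $u$ is smooth, Theorem~\ref{thm:Riv} gives $u=R\circ\hopf\circ Q$ and $E_*=8\pi^2\deg R$. So we are in case (H), and $R$ is a M\"obius transformation.

If $u$ is singular at $x$, Lemma~\ref{lem:stationary} gives $\pi\theta(x)\ge E_*=E(u)$. Then \eqref{eq:mono0} forces $\partial_ru=0$ almost everywhere. After a rotation, $u=v\circ\sigma$ with $v:\Sp^2\to\Sp^2$ nonconstant and weakly harmonic. By (F1), $E(u)=4\pi^2|\deg v|$ and $\deg v\ne0$. The degree argument in the proof of Lemma~\ref{lem:stationary} shows that $u\notin\cX$. So we are in case (G), and $v$ is a conformal diffeomorphism.

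Testing stationarity with the conformal vector fields $\nabla x_i$ gives $\int_{\Sp^3}x_i|\rd u|^2=0$. This yields the balancing condition of Brezis--Coron--Lieb \cite{BCL86},
\[
0=\int_{\Sp^2}y\,|\rd v|^2\,\rd y=2\int_{\Sp^2}v^{-1}.
\]
A conformal diffeomorphism of $\Sp^2$ with mean zero is an isometry. Hence $u=\sigma\circ Q$ for some $Q\in\mathrm O(4)$. This proves both theorems. \qed

\subsection{Proof of Corollary~\ref{cor}}

The inequality is Theorem~\ref{thm:X} applied to the sweepout \eqref{eq:canonical}. If equality holds, that sweepout is optimal, so $u\circ\Phi_a=R\circ\hopf\circ Q$ for some $a$. The converse follows from Lemma~\ref{lem:upper}. \qed

\end{document}
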